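\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{notation}{Notation}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\K}{\mathcal{K}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\dm}{d_{\min}}
\newcommand{\eps}{\varepsilon}
\newcommand{\np}{\nabla^\perp}
\newcommand{\av}[1]{\langle #1\rangle}

\title[Oscillations of gas bubbles in potential flow]{Oscillations of gas bubbles in potential flow: from the free boundary Euler equations to the van Wijngaarden model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $N$ gas bubbles oscillating with large amplitude in an ideal incompressible liquid, without surface tension. The interfaces are free: the bubbles are spherical only at the initial time. Using a decomposition taken from the method of reflections, we show that the Euler equations have a solution on a time interval independent of $N$, provided the radii are small compared with the minimal distance. We then prove quantitative convergence to the kinetic form of the van Wijngaarden model, in which the Rayleigh--Plesset equation is coupled to a mean pressure. For radii of order $1/N$ the convergence holds on every bounded time interval, with rate $N^{-1/3}$ for independent random data. For short times it holds for well distributed clouds with any vanishing volume fraction.
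\end{abstract}

\maketitle

\section{Introduction}
We study $N\geq2$ gas bubbles $(B_i(t))_{1\leq i\leq N}$, with size of order $R$, surrounded by an ideal incompressible liquid of unit density. The liquid fills $\Omega(t)=\R^3\setminus\bigcup_i\overline{B_i(t)}$ and has velocity $R^2\nabla\phi$, where
\begin{equation}\label{laplace}
\Delta\phi=0\ \text{ in }\Omega(t),\qquad \lim_{|x|\to\infty}\phi(t,x)=0.
\end{equation}
The interfaces move with the liquid and the pressure is continuous across them:
\begin{equation}\label{boundary}
\left\{\begin{array}{rcl}
V&=&R^2\,\partial_n\phi,\\[2pt]
\partial_t\phi+\frac{R^2}{2}|\nabla\phi|^2+m_iv_i^{-\kappa}&=&p_\infty(t),
\end{array}\right.\quad\text{on }\partial B_i(t),\qquad v_i:=\frac{|B_i(t)|}{4\pi R^3}.
\end{equation}
Here $V$ is the normal velocity, $\kappa>1$ is the polytropic exponent, and the constant $m_i>0$ measures the gas content of $B_i$. The pressure at infinity $p_\infty\geq0$ is a given bounded continuous function. Initially the bubbles are balls, on each of which the potential is constant:
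\begin{equation}\label{initial}
B_i(0)=B(x_i,Rr_i^0),\qquad \phi(0,\cdot)=\psi_i^0\ \text{ on }\partial B_i(0).
\end{equation}
A liquid at rest corresponds to $\psi_i^0=0$ for all $i$.

\begin{remark}[About the scaling]
The potential and the pressures have been divided by $R^2$, so that the period of a bubble is of order one. In the variable $y=(x-x_i)/R$, the equations do not contain $R$. A bubble creates a potential of order $R/|x-x_i|$. The strength of the collective effects is therefore measured by
$$\gamma:=NR,$$
while the volume fraction of a cloud of unit size is of order $NR^3$.
\end{remark}

The expected description for large $N$ is the following. Each bubble remains a ball with fixed center $x$, and is characterized by $z=(r,\psi,m)$: its rescaled radius, surface potential and gas content. With $P:=m(r^3/3)^{-\kappa}$, the distribution $f(t,x,z)$ of the bubbles and the mean potential $\Phi(t,x)$ solve
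\begin{equation}\label{limit}
\left\{\begin{array}{l}
\partial_tf+\partial_r\Big(\dfrac{\Phi-\psi}{r}\,f\Big)+\partial_\psi\Big(\Big[\dfrac{(\Phi-\psi)^2}{2r^2}+p_\infty-P\Big]f\Big)=0,\\[10pt]
\Delta\Phi=4\pi\gamma\displaystyle\int r(\Phi-\psi)\,f(t,x,dz),\qquad \lim_{|x|\to\infty}\Phi=0.
\end{array}\right.
\end{equation}
In terms of the mean pressure $p:=p_\infty-\partial_t\Phi$, this means that along the characteristics
\begin{equation}\label{RP}
r\ddot r+\frac32\dot r^2=P-p(t,x),\qquad -\Delta p=\gamma\,\partial_t^2\int\frac{4\pi}{3}r^3f(t,x,dz).
\end{equation}
The first equation is the Rayleigh--Plesset equation. When there is one radius at each point, \eqref{RP} is the dilute form of the model of van Wijngaarden \cite{vW} for an incompressible liquid. It is a basic model for pressure waves in bubbly liquids and for bubble clouds, see \cite{DB}. The kinetic version is due to Smereka \cite{Sme}.

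Caflisch, Miksis, Papanicolaou and Ting \cite{CMPT} obtained these equations, together with an acoustic term for the liquid, from the microscopic problem. Their argument is formal and rests on a nonlinear version of the approximation of Foldy \cite{Foldy}. Rigorous effective equations are known in the linear acoustic theory, where the interfaces do not move: see \cite{AZ} at fixed frequency and \cite{MS} in the time domain. A viscous one-dimensional model is homogenized in \cite{HMS}, and reduced models for bubbly flows are obtained by a variational approach in \cite{BG}. Limits with many inclusions of varying radius have also been studied for dissipative problems \cite{NO,AFK,EH}. To our knowledge, the nonlinear system \eqref{limit} has not been derived from the three-dimensional free boundary problem, and a lower bound on the lifespan of \eqref{laplace}--\eqref{initial} that is uniform in $N$ was not known.

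One obstruction is that the spherical shape is violently unstable. The Rayleigh--Taylor sign condition fails whenever $\ddot r>0$, which happens during every oscillation. Spherical harmonics of degree $l$ then grow at a rate of order $\sqrt l$, see \cite{Ple}, and the neighbours of a bubble excite all of them. In this paper we control these modes uniformly in $N$ and derive \eqref{limit}.

\subsection{Main assumptions and results}
For $M\geq1$ we set $\K_M:=[\frac1M,M]\times[-M,M]\times[\frac1M,M]$.

\begin{definition}[Admissible data]\label{def}
A configuration $(x_i,z_i^0)_{1\leq i\leq N}$, with $z_i^0=(r_i^0,\psi_i^0,m_i)$, is $M$-admissible if $z_i^0\in\K_M$ for all $i$. We write
$$d_{ij}:=|x_i-x_j|,\qquad \dm:=\min_{i\neq j}d_{ij}.$$
A probability measure $f_0$ is $M$-admissible if it has compact support in $\R^3\times\K_M$ and if its spatial marginal has a density $\rho\leq M$.

The configuration is $(\lambda,\beta)$-close to $f_0$ if $f_0=\frac1N\sum_i\nu_i$, where each $\nu_i$ is a probability measure supported in $\{|x-x_i|\leq\lambda,\ |z-z_i^0|\leq\beta\}$.
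\end{definition}

The last property holds when $\lambda$ and $\beta$ are both equal to the infinite Wasserstein distance $W_\infty$ between $f_0$ and the empirical measure. We describe the solution by the functions $U_i=(\eta_i,\psi_i)$ on the unit sphere $\Sp$ such that
$$
\partial B_i(t)=\{x_i+Re^{\eta_i(t,\omega)}\omega,\ \omega\in\Sp\},\qquad \psi_i(t,\omega)=\phi(t,x_i+Re^{\eta_i(t,\omega)}\omega).
$$
A solution is called \emph{analytic} if $\eta_i$ and $\psi_i$ are $\mathcal C^1$ in time with values in one of the spaces of analytic functions $X^3_\sigma$, $\sigma>0$, defined in \eqref{norm}. We denote by $\av{\cdot}$ the mean value on $\Sp$, and we set
$$
U_i^\perp:=U_i-\av{U_i},\qquad z_i(t):=(e^{\av{\eta_i}},\av{\psi_i},m_i),\qquad f^N(t):=\frac1N\sum_{i=1}^N\delta_{(x_i,z_i(t))}.
$$
Our first result states that the bubbles remain almost spherical for a time which does not depend on their number or their arrangement.

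\begin{theorem}\label{thm1}
For each $M\geq1$ there are $T_0,c,C>0$ with the following property. For all $N$, all $R$ and every $M$-admissible configuration with $R\leq c\,\dm$, problem \eqref{laplace}--\eqref{initial} has a unique analytic solution on $[0,T_0]$, and
$$
\max_i\sup_{t\leq T_0}\|U_i^\perp(t)\|_{\mathcal C^2(\Sp)}\leq C\frac{R}{\dm}.
$$
\end{theorem}

Let $f_0$ be $M$-admissible. We prove in Proposition \ref{global} that \eqref{limit} has a unique global Lagrangian solution, with characteristics $Z(t,x,z)$. In particular, for every $T>0$ there is $M'$ such that
\begin{equation}\label{bounded}
Z(t,x,z)\in\K_{M'}\quad\text{for all }(t,x,z)\in[0,T]\times\R^3\times\K_M.
\end{equation}
If $T$ is small in terms of $M$, one can take $M'=2M$ for all $\gamma$. Our second result compares each bubble with its characteristic
$$(r_i^*(t),\psi_i^*(t),m_i):=Z(t,x_i,z_i^0).$$

\begin{theorem}\label{thm2}
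Let $f_0$ be $M$-admissible, let $(f,\Phi)$ be the solution of \eqref{limit} with $\gamma=NR$, and let $T,M'$ satisfy \eqref{bounded}. There are $c,C>0$, depending only on $(M,M',T)$, such that the following holds.
\begin{enumerate}
\item[(i)] Consider an $M$-admissible configuration which is $(\lambda,\beta)$-close to $f_0$, with
$$\eps:=\beta+(\gamma\lambda^2)^{1/3}+\frac{\gamma\lambda^3}{\dm}\leq c.$$
Then \eqref{laplace}--\eqref{initial} has a unique analytic solution on $[0,T]$, and
\begin{equation}\label{main}
\max_i\sup_{t\leq T}\Big(\|e^{\eta_i(t)}-r_i^*(t)\|_{\mathcal C^2(\Sp)}+\|\psi_i(t)-\psi_i^*(t)\|_{\mathcal C^2(\Sp)}\Big)\leq C\eps.
\end{equation}
Moreover, for $t\leq T$ and $x\in\Omega(t)$,
$$
W_\infty(f^N(t),f(t))\leq\lambda+C\eps,\qquad |\phi(t,x)-\Phi(t,x)|\leq C\Big(\eps+\frac{R}{\min_i|x-x_i|}\Big).
$$
\item[(ii)] Let the $(x_i,z_i^0)$ be independent with law $f_0$. Assume that $\gamma\geq1/M$, $\theta\in(0,1]$ and
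$$\eps:=\theta^{-1}RN^{2/3}\leq c.$$
Then, with probability at least $1-C(\theta^3+N^{-1/3})$, there is a unique analytic solution on $[0,T]$ and it satisfies \eqref{main}.
\end{enumerate}
\end{theorem}

In case (ii), the variables $(x_i,Z(t,x_i,z_i^0))$ are independent with law $f(t)$, so \eqref{main} gives propagation of chaos. For fixed $\gamma$, of any size, it holds on every bounded time interval with an error of order $N^{-1/3}$.

The strategy comes from the work of Mecherbet \cite{Mec} on sedimentation in Stokes flow, which builds on \cite{HJ}. There, the flow is written as a sum of one-particle solutions. Each particle feels the others through a regular ambient field, which is replaced by its Taylor expansion. The near interactions are controlled by the minimal distance and by the concentration at a scale $\lambda$, and the far ones by a smoothed empirical measure. We apply this scheme to inclusions whose shapes are unknown, with two changes.

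First, we do not sum the series of reflections, which would require $\gamma$ to be small, see \cite{HV,Mec}. We estimate the ambient fields by the maximum principle.

Second, we use the whole Taylor series of the ambient field. In the variable $y$, this field is harmonic and bounded in a ball with radius of order $\dm/R$. Its trace on the bubble thus has a width of analyticity of order $\log(\dm/R)$. We show that the free boundary evolution consumes this width at a bounded rate, however large the width is. What remains at time $T$ yields both existence and near sphericity. The use of a large width of analyticity to obtain a long lifespan in an ill-posed interface problem is known for vortex sheets \cite{CO}, as is the use of norms of Wiener type \cite{DR}.

\subsection{Discussion about the assumptions}
The minimal distance between $N$ independent points is of order $N^{-2/3}$. Hence Theorem \ref{thm2} (ii) reaches the scale of radii at which the initial balls start to overlap.

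Larger radii are covered by (i). For instance, let $f_0=1_{[0,1]^3}(x)\,dx\,\delta_{z_0(x)}$ with $z_0$ Lipschitz, and place the centers on a cubic lattice. Then $\lambda$, $\beta$ and $\dm$ can be taken of order $N^{-1/3}$, so that
$$\eps\leq C\big(N^{-1/3}+(NR^3)^{1/9}\big).$$
It suffices in this case that the volume fraction tends to zero. The cloud may be arbitrarily large compared with the screening length $\gamma^{-1/2}$. When $\gamma\to\infty$, however, we only know that \eqref{bounded} holds uniformly for short times.

We do not treat viscosity, surface tension or the compressibility of the liquid. In particular, the acoustic term of \cite{CMPT} is absent from \eqref{RP}. Uniqueness for the free boundary problem is proved among analytic solutions only.

\subsection{Outline of the paper and main notations}
Section 2 deals with one bubble in a given ambient field. In Section 3 we estimate the ambient fields of a cloud at fixed time. Theorem \ref{thm1} is proved in Section 4. In Section 5 we solve \eqref{limit}, and Section 6 contains the proof of Theorem \ref{thm2}. Two elementary lemmas are left to the appendix.

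\begin{notation}
The sphere carries its normalized measure. We write $h_l$ for the projection of a function $h$ on the spherical harmonics of degree $l$, and recall that $\|h_l\|_{L^\infty}\leq\sqrt{2l+1}\,\|h_l\|_{L^2}$. We set $\np:=\omega\times\nabla_{\Sp}$. Its three components are skew-adjoint and preserve the degree, and
$$\np h\cdot\np k=\nabla_{\Sp}h\cdot\nabla_{\Sp}k,\qquad\|\np h_l\|_{L^2}^2=l(l+1)\|h_l\|_{L^2}^2.$$
For $\sigma\geq0$ and $j\in\{2,3\}$, the space $X^j_\sigma$ is defined by the norm
\begin{equation}\label{norm}
\|h\|_{\sigma,j}:=\sum_{l\geq0}(1+l)^je^{\sigma l}\|h_l\|_{L^2}.
\end{equation}
We have $\|h\|_{L^\infty}\leq\|h\|_{0,2}$ and $X^j_0\subset\mathcal C^{j-1}(\Sp)$. For continuous functions on $[0,\infty)\times\Sp$, the space $Y_\sigma$ is defined by
$$
\|u\|_{Y_\sigma}:=\sum_{l\geq0}(1+l)^2e^{\sigma l}\sup_{\tau\geq0}e^{\tau/2}\|u_l(\tau)\|_{L^2}.
$$
By Lemma \ref{algebra}, these spaces are Banach algebras with a constant independent of $\sigma$. The norm of a vector is the sum of the norms of its components.

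Constants may always depend on $\kappa$ and $\sup p_\infty$. The symbol $\lesssim$ hides a constant which may also depend on $M$, $M'$ and $T$, but not on $N$, $R$, $\gamma$ or $\sigma$.
\end{notation}

\section{One bubble in an ambient field}
\subsection{Equations on the sphere}
We fix a bubble, drop its index, and write $y=(x-x_i)/R=e^s\omega$. Let $b$ be the value of $\partial_s\phi$ on the interface $\{s=\eta\}$. The value of $\np\phi$ there is $\xi:=\np\psi-b\np\eta$. Since $|\nabla_y\phi|^2=e^{-2s}(|\partial_s\phi|^2+|\np\phi|^2)$, the chain rule shows that \eqref{boundary} is equivalent to
\begin{equation}\label{zakharov}
\left\{\begin{array}{l}
\partial_t\eta=e^{-2\eta}(b-\xi\cdot\np\eta),\\[3pt]
\partial_t\psi=e^{-2\eta}\big(\frac12b^2-b\,\xi\cdot\np\eta-\frac12|\xi|^2\big)+p_\infty(t)-m\big(\frac13\av{e^{3\eta}}\big)^{-\kappa}.
\end{array}\right.
\end{equation}
This is the formulation of Zakharov \cite{Zak}, written on the sphere.

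Let $g$ be harmonic in a ball centered at $y=0$ which contains the bubble. Let $w$ be the function which is harmonic outside the bubble, vanishes at infinity, and equals $\psi-g$ on the interface. We denote by $F(t,U,g)$ the right-hand side of \eqref{zakharov} for $U=(\eta,\psi)$ and $\phi=g+w$.

If $U=(\log r,\psi)$ and $g=\Phi$ are constants, then $w=(\psi-\Phi)r/|y|$ and $b=\Phi-\psi$. The equation $\dot U=F(t,U,\Phi)$ then reads
\begin{equation}\label{char}
\dot r=\frac{\Phi-\psi}{r},\qquad\dot\psi=\frac{(\Phi-\psi)^2}{2r^2}+p_\infty-P,
\end{equation}
which is the characteristic system of \eqref{limit}.

\subsection{The exterior Dirichlet problem}
The next lemma is proved by flattening the boundary, as in \cite{NR}. What matters for us is that its constants do not depend on $\sigma$.

\begin{lemma}\label{dirichlet}
There are universal constants $\delta_0\in(0,\frac12)$ and $C$ with the following property. Let $\sigma\geq0$ and $\eta,\psi\in X^3_\sigma$, and assume that $h:=\eta-\av\eta$ satisfies $\|h\|_{\sigma,3}\leq\delta_0$. Let $w$ be harmonic in $\{s>\eta\}$, equal to $\psi$ on $\{s=\eta\}$ and vanishing at infinity. Then $|y||\nabla w|\leq C\|\psi\|_{0,3}$, and $\partial_sw|_{s=\eta}=\mathcal B(h)\psi$, where
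$$
\|\mathcal B(h)\|_{X^3_\sigma\to X^2_\sigma}\leq C,\qquad\|\mathcal B(h)-\mathcal B(h')\|_{X^3_\sigma\to X^2_\sigma}\leq C\|h-h'\|_{\sigma,3}.
$$
\end{lemma}

\begin{proof}
\textbf{1. Change of variables.} We set $D:=(\partial_\tau,\np)$ and
$$\tilde h(\tau,\omega):=\sum_le^{-(l+1)\tau}h_l(\omega),\qquad J:=1+\partial_\tau\tilde h.$$
Then $\|(\tilde h,D\tilde h)\|_{Y_\sigma}\leq C\|h\|_{\sigma,3}$. For $\delta_0$ small we have $J\geq\frac12$, and $s=\av\eta+\tau+\tilde h$ defines a diffeomorphism from $\{\tau\geq0\}$ onto $\{s\geq\eta\}$. Let $u(\tau,\omega):=w(s,\omega)$. The Dirichlet integral of $w$ is a multiple of $\iint e^s(|\partial_sw|^2+|\np w|^2)\,ds\,d\omega$. Hence $w$ is harmonic if and only if, for all test functions $\zeta$,
\begin{equation}\label{weak}
\iint e^\tau(Du+S)\cdot D\zeta\,d\tau\,d\omega=0,
\end{equation}
where $S=Q(h)Du$ and
$$
\mathbb I_4+Q(h):=e^{\tilde h}\begin{pmatrix}(1+|\np\tilde h|^2)/J&-(\np\tilde h)^\top\\-\np\tilde h&J\,\mathbb I_3\end{pmatrix}.
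$$
The entries of $Q$ are convergent power series in $(\tilde h,D\tilde h)$ without constant term. By Lemma \ref{algebra}, for $\delta_0$ small,
\begin{equation}\label{Q}
Q(0)=0,\qquad\|Q(h)-Q(h')\|_{Y_\sigma}\leq C\|h-h'\|_{\sigma,3}.
\end{equation}

\textbf{2. The flat problem.} We solve \eqref{weak} with $u(0)=\psi$ for a given $S=(S^0,S^1)\in Y_\sigma\times(Y_\sigma)^3$. Fix $l$ and set $k=l+\frac12$, $\hat u=e^{\tau/2}u_l$ and $\hat S=e^{\tau/2}S_l$. The equation becomes
$$
-\partial_\tau^2\hat u+k^2\hat u=\partial_\tau\hat S^0+\tfrac12\hat S^0+\np\cdot\hat S^1.
$$
With $G(\tau,\tau'):=\frac1{2k}(e^{-k|\tau-\tau'|}-e^{-k(\tau+\tau')})$, a solution is
$$
\hat u(\tau)=e^{-k\tau}\psi_l+\int_0^\infty\Big[G\,\big(\tfrac12\hat S^0+\np\cdot\hat S^1\big)-\partial_{\tau'}G\,\hat S^0\Big]d\tau'.
$$
The functions $kG$, $\partial_\tau G$ and $\partial_{\tau'}G$ are bounded by $e^{-k|\tau-\tau'|}$. The derivative $\partial_\tau\partial_{\tau'}G$ is the sum of a Dirac mass at $\tau=\tau'$ and of a function bounded by $ke^{-k|\tau-\tau'|}$. Since $k\geq\frac12$, we find that $\hat u$ is $\mathcal C^1$ and
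$$
\sup_\tau\big(k\|\hat u\|_{L^2}+\|\partial_\tau\hat u\|_{L^2}\big)\leq C\big(k\|\psi_l\|_{L^2}+\sup_\tau\|\hat S\|_{L^2}\big).
$$
Summing over $l$, we obtain a solution which is linear in $(\psi,S)$ and satisfies
$$\|(u,Du)\|_{Y_\sigma}\leq C(\|\psi\|_{\sigma,3}+\|S\|_{Y_\sigma}).$$
We write $Du=\mathcal T_0\psi+\mathcal T_1S$.

\textbf{3. Conclusion.} For $\delta_0$ small, \eqref{Q} shows that $\mathcal T_1Q(h)$ has norm at most $\frac12$ on $(Y_\sigma)^4$. We thus obtain a solution of \eqref{weak} with $S=Q(h)Du$, for which
$$Du=(\mathbb I-\mathcal T_1Q(h))^{-1}\mathcal T_0\psi.$$
This operator is bounded and Lipschitz in $h$, with universal constants. The corresponding function of $y$ is $\mathcal C^1$ up to the boundary, harmonic and vanishes at infinity, so it coincides with $w$. The lemma follows from the formulas $\partial_sw=\partial_\tau u/J$ and $\np w=\np u-\partial_sw\,\np\tilde h$, since the trace at $\tau=0$ maps $Y_\sigma$ into $X^2_\sigma$ with norm at most one.
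\end{proof}

\subsection{Estimate of the vector field}
We introduce the convex set
$$
\U_\sigma(M):=\big\{U=(\eta,\psi)\in(X^3_\sigma)^2:\ |\av\eta|\leq\log M,\ |\av\psi|\leq M,\ \|U^\perp\|_{\sigma,3}\leq\delta_0\big\}.
$$
For $U\in\U_0(M)$, the interface lies in $\{\frac1{2M}<|y|<2M\}$ and $|\psi|\leq2M$.

\begin{proposition}\label{field}
For each $M\geq1$ there is $C_M\geq4M$ with the following property. Let $\sigma\geq0$, $\varrho\geq C_Me^\sigma$, $A>0$ and $m\leq M$. Consider the pairs $(U,g)$ such that $U\in\U_\sigma(M)$ and $g$ is harmonic in $B(0,\varrho)$ with $|g|\leq A$. On this set, $F(t,\cdot,\cdot)$ is bounded and Lipschitz from $(X^3_\sigma)^2\times L^\infty(B(0,\varrho))$ to $(X^2_\sigma)^2$. Moreover, $\nabla(g+w)$ is bounded in the part of $B(0,2M)$ outside the bubble. All the bounds depend only on $M$ and $A$.
\end{proposition}

\begin{proof}
We expand $g=\sum_l|y|^lg_l(\omega)$, where $\|g_l\|_{L^2}\leq\varrho^{-l}\|g\|_{L^\infty}$. On the interface,
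$$g=\sum_le^{l\eta}g_l,\qquad\partial_sg=\sum_ll\,e^{l\eta}g_l.$$
By Lemma \ref{algebra}, there is a universal $C_0\geq2$ such that
$$\|e^{l\eta}\|_{\sigma,3}\leq(C_0M)^l,\qquad\|e^{l\eta}-e^{l\eta'}\|_{\sigma,3}\leq l(C_0M)^l\|\eta-\eta'\|_{\sigma,3}.$$
We take $C_M=2C_0M$. The terms of both series, and their Lipschitz constants with respect to $\eta$, are then bounded in $X^3_\sigma$ by $C(1+l)^52^{-l}\|g\|_{L^\infty}$. The two traces are linear in $g$, so they are bounded and Lipschitz in $(\eta,g)$ with values in $X^3_\sigma$. By Lemma \ref{dirichlet},
$$b=\mathcal B(\eta-\av\eta)\big(\psi-g|_{s=\eta}\big)+\partial_sg|_{s=\eta}$$
is bounded and Lipschitz with values in $X^2_\sigma$. The same is true of $\np\eta$, $\np\psi$, $e^{-2\eta}$ and $\av{e^{3\eta}}^{-\kappa}$, and $F$ is a polynomial in these quantities. The gradient bound follows from Lemma \ref{dirichlet} and interior estimates for $g$.
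\end{proof}

\section{Analysis of the stationary problem}
In this section time is fixed. We set
$$L:=\frac{\dm}{4R}.$$
Let $U=(U_i)_i\in\U_0(M)^N$ and assume that $L\geq C_M$. Let $\Omega[U]$ be the exterior of the corresponding bubbles. Let $\phi[U]$ be the harmonic function in $\Omega[U]$ which has boundary values $(\psi_i)_i$ and vanishes at infinity.

In the variable $y=(x-x_i)/R$, the shell $\mathcal A_i:=\{2M<|y|<3L\}$ lies in the liquid. There is a unique decomposition
$$\phi[U]=g_i[U]+w_i\quad\text{in }\mathcal A_i,$$
where $g_i[U]$ is harmonic in $B(0,3L)$, and $w_i$ is harmonic in $\{|y|>2M\}$ and vanishes at infinity. The formula $w_i=\phi[U]-g_i[U]$ extends $w_i$ up to the $i$-th interface. Thus $w_i$ is the one-bubble solution of Section 2 for the ambient field $g_i[U]$, and \eqref{laplace}--\eqref{boundary} takes the form
\begin{equation}\label{system}
\partial_tU_i=F(t,U_i,g_i[U]),\qquad1\leq i\leq N,
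\end{equation}
with $m=m_i$ in the $i$-th equation. By Liouville's theorem, we have $\phi[U]=\sum_jw_j$ and $g_i[U]=\sum_{j\neq i}w_j$ as functions of $x$. These are the relations that the method of reflections solves by iteration.

\begin{proposition}\label{ambient}
For $U,U'\in\U_0(M)^N$ and $L\geq C_M$, we have $\|g_i[U]\|_{L^\infty(B(0,L))}\lesssim1$ and
$$
\|g_i[U]-g_i[U']\|_{L^\infty(B(0,L))}+\|\phi[U]-\phi[U']\|_{L^\infty(\Omega[U]\cap\Omega[U'])}\lesssim\max_j\|U_j-U_j'\|_{L^\infty}.
$$
\end{proposition}

\begin{proof}
Let $\varphi=g+w$ be the decomposition of a bounded harmonic function in $\mathcal A_i$. For $|y|\geq4M$, Green's formula expresses $w(y)$ in terms of $\varphi$ and $\nabla\varphi$ on the sphere $\{|y|=3M\}$. Interior estimates then give $|w|\leq C\|\varphi\|_{L^\infty(\mathcal A_i)}$ for $|y|\geq4M$. This bounds $g$ on $\{|y|=L\}$, and therefore
\begin{equation}\label{shell}
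\|g\|_{L^\infty(B(0,L))}\leq C\|\varphi\|_{L^\infty(\mathcal A_i)}.
\end{equation}
The maximum principle gives $|\phi[U]|\leq2M$, which proves the first bound. By Proposition \ref{field}, it follows that $|\nabla_y\phi[U]|\lesssim1$ in the liquid part of $\{|y|<2M\}$, and likewise for $U'$.

A boundary point of $\Omega[U]\cap\Omega[U']$ has the form $y=e^{\max(\eta_j,\eta_j')(\omega)}\omega$ for some $j$. Integrating along the ray between the two interfaces, we find at this point
$$|\phi[U]-\phi[U']|\lesssim|\psi_j-\psi_j'|(\omega)+|\eta_j-\eta_j'|(\omega).$$
The maximum principle gives the estimate of $\phi[U]-\phi[U']$. Since $\Omega[U]\cap\Omega[U']$ contains $\mathcal A_i$, we conclude by applying \eqref{shell} to this difference.
\end{proof}

\section{Control of the bubble shapes}
We use the abstract Cauchy--Kovalevskaya theorem in the following form.

\begin{theorem}[Nishida \cite{Nis}]\label{CK}
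Let $(\mathcal E_\alpha)_{0<\alpha<1}$ be Banach spaces with $\mathcal E_\alpha\subset\mathcal E_{\alpha'}$ and $\|\cdot\|_{\alpha'}\leq\|\cdot\|_\alpha$ for $\alpha'<\alpha$. Assume that, for all $\alpha'<\alpha$, the map $\mathcal F$ is continuous from $[0,1]\times\{\|u\|_\alpha<\delta\}$ to $\mathcal E_{\alpha'}$ and satisfies on this set
$$
\|\mathcal F(t,u)-\mathcal F(t,u')\|_{\alpha'}\leq A\frac{\|u-u'\|_\alpha}{\alpha-\alpha'},\qquad\|\mathcal F(t,0)\|_\alpha\leq\frac A{1-\alpha}.
$$
Then there is $a>0$, depending only on $A$ and $\delta$, such that the problem $\dot u=\mathcal F(t,u)$, $u(0)=0$, has a unique solution which, for each $\alpha$, is $\mathcal C^1$ on $[0,a(1-\alpha))$ with values in $\{\|u\|_\alpha<\delta\}$.
\end{theorem}

The next proposition shows that the solution exists, and is almost spherical, as long as its radial part stays bounded.

\begin{proposition}\label{continuation}
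For each $M$ there is $t_*>0$, and for each $(M,T)$ there is $L_0$, such that the following holds. If the initial configuration is $M$-admissible and $L\geq L_0$, then \eqref{system} has a unique analytic solution on an interval $[0,T_1]$ with $\min(t_*,T)\leq T_1\leq T$. It satisfies
$$U_i(t)\in\U_1(2M),\qquad\|U_i^\perp(t)\|_{1,3}\lesssim\frac1L.$$
If $T_1<T$, then $z_i(T_1)\notin\K_M$ for some $i$.
\end{proposition}

\begin{proof}
Let $E_\sigma$ be the space $(X^3_\sigma)^{2N}$ with the norm $\max_i\|U_i\|_{\sigma,3}$. We use two consequences of \eqref{norm}, valid for $0\leq\sigma'<\sigma$:
\begin{align}
\|h\|_{\sigma',3}&\leq\frac3{\sigma-\sigma'}\|h\|_{\sigma,2}&&\text{if }\sigma-\sigma'\leq2,\label{cauchy}\\
\|h\|_{\sigma',3}&\leq e^{-(\sigma-\sigma')}\|h\|_{\sigma,3}&&\text{if }\av h=0.\label{gain}
\end{align}

\textbf{1. One time step.} Set $\sigma_0:=\log(L/C_{2M})$ and let $2\leq\sigma\leq\sigma_0$. Assume that at some time $t_0$
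\begin{equation}\label{step}
z_i(t_0)\in\K_M,\qquad\|U_i^\perp(t_0)\|_{\sigma,3}\leq\delta_0/2,\qquad1\leq i\leq N.
\end{equation}
For $0\leq\sigma'\leq\sigma$, the ball of $E_{\sigma'}$ with center $U(t_0)$ and radius $\delta_0/2$ lies in $\U_{\sigma'}(2M)^N$. We apply Proposition \ref{ambient}, and Proposition \ref{field} with $\varrho=L$. On this ball, each component of the right-hand side of \eqref{system} is bounded and Lipschitz with values in $(X^2_{\sigma'})^2$, with constants depending only on $M$.

By \eqref{cauchy}, Theorem \ref{CK} applies to $U-U(t_0)$ in the scale $\mathcal E_\alpha=E_{\sigma-2+2\alpha}$. Taking $\alpha=\frac12$, we obtain a solution on $[t_0,t_0+t_*]$ with values in $\U_{\sigma-1}(2M)^N$, where $t_*$ depends only on $M$. By \eqref{gain}, on this interval
\begin{equation}\label{after}
\|U_i^\perp\|_{\sigma-2,3}\leq\delta_0/e<\delta_0/2,\qquad\|U_i^\perp\|_{1,3}\leq e^{2-\sigma}\delta_0.
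\end{equation}

\textbf{2. Iteration.} Set $\sigma_k:=\sigma_0-2k$, and take $L_0$ so large that $\sigma_k\geq3$ for all $k\leq T/t_*$. Since $U_i^\perp(0)=0$, condition \eqref{step} holds at time $0$ with $\sigma=\sigma_0$. If it holds at time $kt_*$ with $\sigma_k$, then by \eqref{after} it holds at time $(k+1)t_*$ with $\sigma_{k+1}$, unless some $z_i((k+1)t_*)$ is outside $\K_M$. We stop when this happens or when time $T$ is reached. This defines $T_1$. On $[0,T_1]$, the second bound in \eqref{after} gives
$$\|U_i^\perp\|_{1,3}\leq\delta_0\,e^{2+2T/t_*}\,\frac{C_{2M}}L.$$

\textbf{3. Uniqueness.} Consider another analytic solution, with values in $E_\sigma$ for some $\sigma\in(0,1]$, and let $t_0$ be the last time up to which the two agree. If $t_0<T_1$, both remain for a while in the ball of $E_\sigma$ with center $U(t_0)$ and radius $\delta_0/2$. This ball lies in $\U_\sigma(4M)^N$. We may assume $L_0\geq eC_{4M}$. The uniqueness part of Theorem \ref{CK}, in the scale $E_{\alpha\sigma}$, then shows that the solutions agree beyond $t_0$, a contradiction.
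\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
We apply Proposition \ref{continuation} with $T=T_0:=t_*$, and we recall that $X^3_1\subset\mathcal C^2(\Sp)$ and $1/L=4R/\dm$.
\end{proof}

\begin{remark}
The initial bubbles need not be exact balls. If $\|U_i^\perp(0)\|_{\sigma,3}\leq\delta_0/2$ for some large $\sigma$, the iteration can be started from $\min(\sigma,\sigma_0)$. The proposition then holds with $1/L+e^{-\sigma}$ in place of $1/L$.
\end{remark}

\section{Analysis of the limiting equation}
Let $f_0$ be $M$-admissible. We write $f_0=f_0(x,dz)\,dx$, where $f_0(x,\cdot)$ has mass $\rho(x)$. A \emph{Lagrangian solution} of \eqref{limit} is given by a map $Z=(r,\psi,m)(t,x,z)$ with $Z(0,x,z)=z$ and the following properties. It is $\mathcal C^1$ in time with values in $\mathcal C_b(\R^3\times\K_M)$, the radius $r$ is bounded away from zero locally in time, $m$ is constant in time, and \eqref{char} holds with
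\begin{equation}\label{potential}
\Phi(t,x)=-\gamma\int\frac{q(t,x',z')}{|x-x'|}\,f_0(dx',dz'),\qquad q:=r(\Phi-\psi)=r^2\dot r.
\end{equation}
The measure $f(t)$ is the image of $f_0$ under $(x,z)\mapsto(x,Z(t,x,z))$.

\begin{proposition}\label{global}
For every $\gamma>0$ there is a unique Lagrangian solution, and it is defined for all $t\geq0$. Property \eqref{bounded} holds with $M'=2M$ for some $T>0$ depending only on $M$. Whenever \eqref{bounded} holds, we have on $[0,T]$
\begin{equation}\label{regular}
|\Phi|+|\partial_t\Phi|\lesssim1,\qquad|\nabla\Phi|\lesssim\sqrt\gamma,\qquad|\Delta\Phi|\lesssim\gamma,
\end{equation}
and $Z$ and $q$ are Lipschitz functions of $(t,\sqrt\gamma\,x,z)$ with constant $\lesssim1$.
\end{proposition}

\begin{proof}
\textbf{1. Local theory.} For given functions $(r,\psi)$, equation \eqref{potential} reads
\begin{equation}\label{screened}
-\Delta\Phi+4\pi\gamma a\Phi=4\pi\gamma j,\qquad a:=\int r\,f_0(x,dz),\quad j:=\int r\psi\,f_0(x,dz),
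\end{equation}
with $\Phi\to0$ at infinity. For any bounded source $j$, the maximum principle shows that $|j|\leq Aa$ implies $|\Phi|\leq A$. In particular, solutions are unique. Since $a$ is bounded with compact support, $\Phi\mapsto|x|^{-1}*(a\Phi)$ is compact on $\mathcal C_0(\R^3)$. The Fredholm alternative then gives a solution in $\mathcal C_0\cap\dot H^1$, which depends smoothly on $(r,\psi)$. It satisfies $\|\Phi\|_\infty\leq\|\psi\|_\infty$.

Let $Z,Z'$ take values in $\K_{M'}$. The difference $\Phi-\Phi'$ solves \eqref{screened} with $j$ replaced by
$$\int\big(r\psi-r'\psi'-(r-r')\Phi'\big)f_0(x,dz).$$
As $\rho\leq M'a$, we get $\|\Phi-\Phi'\|_\infty\lesssim\|Z-Z'\|_\infty$. Thus \eqref{char} is a differential equation in $\mathcal C_b$ whose right-hand side is locally bounded and Lipschitz, uniformly in $\gamma$. This gives a unique maximal solution, the claim with $M'=2M$, and the bounds on $\Phi$, $\partial_t\Phi$ and $\Delta\Phi$. The bound on $\nabla\Phi$ follows from $\|\nabla\Phi\|_\infty^2\leq C\|\Phi\|_\infty\|\Delta\Phi\|_\infty$. Gronwall's lemma applied to \eqref{char} gives the Lipschitz bounds.

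\textbf{2. Sign of the pressure.} Let $p:=p_\infty-\partial_t\Phi$. From \eqref{char} we compute $\partial_tq=r(\frac12\dot r^2+P-p)$. Hence
$$-\Delta p+4\pi\gamma ap=4\pi\gamma\int r\big(\tfrac12\dot r^2+P\big)f_0(x,dz)\geq0.$$
Since $p\to p_\infty\geq0$ at infinity, we have $p\geq0$.

\textbf{3. Global existence.} Assume that the maximal time $T^*$ is finite. In this step, constants may depend on $T^*$, $\gamma$ and $f_0$. We set
$$v:=\frac{r^3}3,\qquad H:=\frac12r^3\dot r^2+\frac{m\,v^{1-\kappa}}{\kappa-1}.$$
Then $\dot v=q$, $\dot H=-pq$ and $|q|\leq\sqrt{2rH}\leq1+v+H$. Using \eqref{potential}, we find
$$
\frac d{dt}\Big(\int(H+v)\,df_0+\frac1{8\pi\gamma}\int|\nabla\Phi|^2dx\Big)=(1-p_\infty)\int q\,df_0.
$$
By Gronwall's lemma and Sobolev's inequality, $\Phi(t)$ is bounded in $L^6$ on $[0,T^*)$.

Fix $(t,x,z)$. Set $\mu:=1+\int_0^tp(t',x)\,dt'$ and $\bar r:=\max(1,\sup_{[0,t]}r)$. The definition of $p$ gives $\mu\leq C+|\Phi(t,x)|$. Since $p\geq0$, we have $\frac d{dt}\sqrt H\leq p\sqrt r$, so that
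$$\sqrt H\leq C\mu\,\bar r^{1/2}\quad\text{on }[0,t].$$
Next, $|\frac d{dt}r^{5/2}|\leq C\sqrt H$ gives $\bar r^{5/2}\leq C\mu\,\bar r^{1/2}$, that is $\bar r\leq C\mu^{1/2}$. It follows that $|q|\leq C\mu^{3/2}$, and so
$$|\Delta\Phi(t)|\leq C\rho\,\big(1+|\Phi(t)|^{3/2}\big).$$
The right-hand side is bounded in $L^4$ and has fixed compact support. Hence $\Phi$ is bounded on $[0,T^*)\times\R^3$, and so are $\mu$, $r$ and $H$. Since $\kappa>1$ and $m\geq1/M$, the bound on $H$ controls $1/r$, and then $\dot r$ and $\psi=\Phi-r\dot r$. Thus $Z$ remains in some $\K_{M'}$, which contradicts the maximality of $T^*$.
\end{proof}

\section{Proof of Theorem \ref{thm2}}
We regard $U_i^*(t):=(\log r_i^*(t),\psi_i^*(t))$ as constant functions on $\Sp$. They describe a cloud of exact balls. We measure the error made in replacing its ambient fields by the mean potential by
$$
\mathcal D(t):=\max_i\big|g_i[U^*(t)](0)-\Phi(t,x_i)\big|,\qquad\mathcal D:=\sup_{t\leq T}\mathcal D(t).
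$$
We first bound the error in the dynamics by $\mathcal D+1/L$. We then estimate $\mathcal D$ in the two cases of the theorem. This second task is a quantitative form of the homogenization of the Dirichlet problem in a perforated domain, see \cite{CM,FOT}.

\subsection{Step 1. Stability}
\begin{lemma}\label{stability}
If $\mathcal D+1/L$ is small enough in terms of $(M,M',T)$, then the analytic solution exists on $[0,T]$, is unique, and satisfies
$$\max_i\sup_{t\leq T}\|U_i(t)-U_i^*(t)\|_{0,3}\lesssim\mathcal D+\frac1L.$$
\end{lemma}

\begin{proof}
We apply Proposition \ref{continuation} with $2M'$ in place of $M$. On $[0,T_1]$, let $\delta(t):=\max_i|\av{U_i}-U_i^*|$. Then $\|U_i-U_i^*\|_{0,3}\lesssim\delta+1/L$.

Set $\varrho:=C_{4M'}$. The function $g_i[U^*]$ is harmonic and bounded in $B(0,L)$, so its oscillation on $B(0,\varrho)$ is $\lesssim1/L$. Together with Proposition \ref{ambient}, this gives
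$$\|g_i[U]-\Phi(t,x_i)\|_{L^\infty(B(0,\varrho))}\lesssim\delta+\frac1L+\mathcal D.$$
By \eqref{char} we have $\dot U_i^*=F(t,U_i^*,\Phi(t,x_i))$. We subtract this from the mean value of \eqref{system}, and use Proposition \ref{field} with $\sigma=0$. We obtain
$$\delta(t)\lesssim\int_0^t\Big(\delta(t')+\frac1L+\mathcal D\Big)dt'.$$
Hence $\delta\lesssim\mathcal D+1/L$ on $[0,T_1]$. If this quantity is small, then \eqref{bounded} shows that $z_i(T_1)\in\K_{2M'}$ for all $i$. Therefore $T_1=T$.
\end{proof}

In the next two steps we fix $t\leq T$ and write
$$\phi^*:=\phi[U^*(t)],\qquad\Omega^*:=\Omega[U^*(t)],\qquad\Phi_i:=\Phi(t,x_i),\qquad q_i:=q(t,x_i,z_i^0).$$
Thus $\psi_i^*=\Phi_i-q_i/r_i^*$. Let $\Sigma_i$ be the shell $\{r_i^*\leq|y|\leq2r_i^*\}$ around $x_i$. In $\Sigma_i$, the spherical means of $\phi^*$ have the form $g_i[U^*](0)+\text{const}/|y|$. Comparing them on the two boundary spheres, we get
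\begin{equation}\label{reduction}
\mathcal D(t)\leq3\max_i\ \sup_{\Sigma_i}\Big|\phi^*-\Phi_i+\frac{q_i}{|y|}\Big|.
\end{equation}

\subsection{Step 2. Deterministic configurations}
We consider case (i). Lemma \ref{sums} gives $R\lesssim\gamma\lambda^3$. Consequently
\begin{equation}\label{small}
\frac1L+\frac R\lambda+\sqrt\gamma\,(\lambda+R)\lesssim\eps.
\end{equation}
We smooth the cloud at the scale $\ell:=\lambda(\gamma\lambda^2)^{-1/3}\geq\lambda$, for which $\lambda/\ell=\gamma\ell^2\leq\eps$. Let $\chi$ be a smooth radial probability density, supported in $B(0,1)$ and positive on $\overline{B(0,2/3)}$. We set
$$\chi_\ell:=\ell^{-3}\chi(\cdot/\ell),\qquad K_\ell:=\frac1{|x|}-\chi_\ell*\frac1{|x|}.$$
By Newton's theorem, $K_\ell$ is supported in $B(0,\ell)$ and satisfies $0\leq K_\ell\leq|x|^{-1}$ and $|x|^{-1}-K_\ell\leq C/\ell$. Away from the origin, $\Delta K_\ell=4\pi\chi_\ell$. We define an approximate potential and a barrier by
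$$
\phi^a:=\chi_\ell*\Phi-R\sum_jq_jK_\ell(\cdot-x_j),\qquad\Theta:=R\sum_jK_{3\ell}(\cdot-x_j).
$$

Let $x\in\overline{\Omega^*}$ and let $x_i$ be a nearest center. Then $|x-x_j|\geq d_{ij}/2$ for $j\neq i$, and Lemma \ref{sums} yields
\begin{equation}\label{near}
\sum_{j\neq i,\ |x-x_j|\leq3\ell}\frac R{|x-x_j|}\lesssim\gamma\Big(\frac{\lambda^3}{\dm}+\ell^2\Big)\lesssim\eps.
\end{equation}
In particular, $0\leq\Theta\lesssim1$ in $\overline{\Omega^*}$. By \eqref{regular} we also have
\begin{equation}\label{mollify}
|\chi_\ell*\Phi-\Phi|=\frac1{4\pi}|K_\ell*\Delta\Phi|\lesssim\gamma\ell^2\leq\eps.
\end{equation}
In $\Sigma_i$, we have $\Phi=\Phi_i+O(\sqrt\gamma R)$ and $RK_\ell(x-x_i)=1/|y|+O(R/\ell)$. With \eqref{small}, \eqref{near} and \eqref{mollify}, this gives
\begin{equation}\label{local}
\phi^a=\Phi_i-\frac{q_i}{|y|}+O(\eps)\quad\text{in }\Sigma_i.
\end{equation}
In particular, $|\phi^a-\phi^*|\lesssim\eps$ on $\partial\Omega^*$.

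We now use the decomposition $f_0=\frac1N\sum_j\nu_j$. In $\Omega^*$,
$$
\Delta\phi^a(x)=4\pi R\sum_j\int\big[\chi_\ell(x-x')\,q(t,x',z')-\chi_\ell(x-x_j)\,q_j\big]\,\nu_j(dx',dz').
$$
The $j$-th integrand vanishes unless $|x-x_j|\leq2\ell$. By Proposition \ref{global}, it is bounded by a multiple of $\ell^{-3}(\lambda/\ell+\sqrt\gamma\lambda+\beta)$. Therefore
$$|\Delta\phi^a|\leq C\eps\,4\pi R\sum_j\chi_{3\ell}(\cdot-x_j)=C\eps\,\Delta\Theta\quad\text{in }\Omega^*.$$
The two functions $\pm(\phi^a-\phi^*)+C\eps\Theta$ are thus subharmonic in $\Omega^*$. They vanish at infinity and are $\lesssim\eps$ on the boundary. Since $\Theta\geq0$, we conclude that
\begin{equation}\label{comparison}
|\phi^a-\phi^*|\lesssim\eps\quad\text{in }\Omega^*.
\end{equation}
By \eqref{reduction}, \eqref{local} and \eqref{comparison}, we have $\mathcal D\lesssim\eps$. Lemma \ref{stability} then gives existence, uniqueness and \eqref{main}.

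On the support of $\nu_i$ we have $|Z(t,x,z)-Z(t,x_i,z_i^0)|\lesssim\sqrt\gamma\lambda+\beta\lesssim\eps$. Transporting the initial coupling and using \eqref{main}, we obtain the bound on $W_\infty$.

It remains to estimate $\phi-\Phi$. Both potentials are bounded, so we may assume that $\min_i|x-x_i|>8M'R$. Then $x\in\Omega(t)\cap\Omega^*$, and Proposition \ref{ambient} gives $|\phi-\phi^*|\lesssim\eps$. We conclude with \eqref{comparison}, \eqref{near} and \eqref{mollify}. This proves (i).

\subsection{Step 3. Random configurations}
We consider case (ii). Here we compare $\phi^*$ with the potential of point sources
$$
\phi^p(x):=-\sum_j\frac{Rq_j}{|x-x_j|},\qquad\text{and we set}\qquad e(t):=\max_i\Big|\Phi_i+\sum_{j\neq i}\frac{Rq_j}{d_{ij}}\Big|.
$$
Let $A:=\sup_{\Omega^*}|\phi^p-\phi^*|$. Near $x_i$, the function $\phi^p+q_i/|y|$ is harmonic in $B(0,L)$, and it is $\lesssim1+A$ on the boundary of this ball. At $y=0$ it differs from $\Phi_i$ by at most $e(t)$. Hence
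$$\Big|\phi^p-\Phi_i+\frac{q_i}{|y|}\Big|\leq e(t)+C\,\frac{1+A}L\quad\text{in }\Sigma_i.$$
On the $i$-th interface, the left-hand side equals $|\phi^p-\phi^*|$. The maximum principle then gives $A\leq e(t)+C(1+A)/L$. For $L$ large we absorb the last term, and \eqref{reduction} yields
\begin{equation}\label{De}
\mathcal D(t)\lesssim e(t)+\frac1L.
\end{equation}

We discard two events. The first is $\{\dm<\theta N^{-2/3}\}$. Since $\rho\leq M$, it has probability $\lesssim\theta^3$. The second is that some center has two other centers within distance $d:=N^{-5/9}$. It has probability $\lesssim N^3d^6=N^{-1/3}$. Outside these events, $1/L\leq4\eps$, and the indices $j$ with $d_{ij}\leq d$ contribute $O(\eps)$ to $e(t)$.

Fix $i$ and $t$, and condition on $(x_i,z_i^0)$. The variables $\zeta_j:=Rq_j\,d_{ij}^{-1}1_{d_{ij}>d}$, $j\neq i$, are independent and have the same law. They satisfy $|\zeta_j|\lesssim RN^{5/9}$ and $\mathbb E\zeta_j^2\lesssim R^2$. By \eqref{potential},
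$$\Big|\Phi_i+\sum_{j\neq i}\mathbb E\zeta_j\Big|\lesssim R+NRd^2\lesssim R.$$
Bernstein's inequality gives, for some $c'>0$,
$$
\mathbb P\Big(\Big|\sum_{j\neq i}(\zeta_j-\mathbb E\zeta_j)\Big|>RN^{2/3}\Big)\leq2\exp\Big(-\frac{2c'N^{4/3}}{N+N^{11/9}}\Big)\leq2e^{-c'N^{1/9}}.
$$
We apply this for all $i$, and for all $t$ in a grid of $[0,T]$ with mesh $RN^{2/3}$. Since $\gamma\geq1/M$, the grid has $\lesssim N^{1/3}$ points. By \eqref{De}, with probability at least $1-C(\theta^3+N^{-1/3})$, we have $\mathcal D(t)\lesssim\eps$ at every point of the grid.

Finally, Propositions \ref{ambient} and \ref{global} show that $t\mapsto\mathcal D(t)$ is Lipschitz with constant $\lesssim1$. Hence $\mathcal D\lesssim\eps$, and Lemma \ref{stability} completes the proof of Theorem \ref{thm2}.\qed

\appendix
\section{Technical lemmas}

\begin{lemma}\label{algebra}
There is a universal constant $C$ such that $\|hk\|\leq C\|h\|\,\|k\|$ in each of the spaces $X^2_\sigma$, $X^3_\sigma$ and $Y_\sigma$, for all $\sigma\geq0$.
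\end{lemma}

\begin{proof}
By symmetry, it suffices to consider a product $h_lk_n$ with $n\leq l$. It contains only degrees between $l-n$ and $l+n$. Each of these $2n+1$ components has $L^2$ norm at most
$$\|h_lk_n\|_{L^2}\leq\sqrt{2n+1}\,\|h_l\|_{L^2}\|k_n\|_{L^2}.$$
For $j\in\{2,3\}$ we have
$$(2n+1)^{3/2}(1+l+n)^je^{\sigma(l+n)}\leq C\,(1+l)^je^{\sigma l}\,(1+n)^je^{\sigma n}.$$
Summing over $l$ and $n$ gives the claim for $X^j_\sigma$. Each component was bounded separately, so the supremum over $\tau$ may be taken before summing. This gives the claim for $Y_\sigma$.
\end{proof}

The second lemma is a local version of \cite[Lemma A.1]{Mec}.

\begin{lemma}\label{sums}
Assume that the configuration is $(\lambda,\beta)$-close to an $M$-admissible measure. Then $R\lesssim\gamma\lambda^3$ and, for all $i$ and all $\ell\geq\lambda$,
$$\sum_{j\neq i,\ d_{ij}\leq\ell}\frac R{d_{ij}}\lesssim\gamma\Big(\frac{\lambda^3}{\dm}+\ell^2\Big).$$
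\end{lemma}

\begin{proof}
Let $s\geq\lambda$. If $d_{ij}\leq s$, the spatial marginal of $\nu_j$ is supported in $\overline{B(x_i,2s)}$. Since $\rho\leq M$, the number of such indices, including $j=i$, is $\lesssim Ns^3$. For $s=\lambda$ this gives $1\lesssim N\lambda^3$, which is the first claim. It also shows that the indices with $d_{ij}\leq\lambda$ contribute $\lesssim\gamma\lambda^3/\dm$ to the sum. Those with $2^k\lambda<d_{ij}\leq2^{k+1}\lambda$ contribute $\lesssim\gamma(2^k\lambda)^2$. We sum over the integers $k\geq0$ such that $2^k\lambda\leq\ell$.
\end{proof}

\end{document}
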